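# Global stability of a uniform magnetic field in three-dimensional viscous MHD, uniformly in the resistivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence for the compressible viscous non-resistive MHD equations on $\mathbb R^3$ near a uniform magnetic field, with no symmetry or admissibility condition on the data. The proof also covers the incompressible equations and is uniform in the resistivity $\eta\in[0,1]$. The energy is $O(t^{-1/2})$ uniformly in $\eta$, and the limit $\eta\to0$ is uniform in time. For $\eta=0$ this decay rate is attained exactly when the initial field lines have a nonzero net displacement.

## 1. Introduction

Consider on $\mathbb R^3$ the system

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla P(\rho)=Lu+(\nabla\times B)\times B,\\
&B_t=\nabla\times(u\times B)+\eta\Delta B,\qquad \operatorname{div}B=0.
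\end{aligned}\tag{C}
$$

Here $L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$ with $\mu>0$ and $2\mu+\lambda>0$. The pressure law $P$ is smooth, and $\gamma:=P'(1)>0$. We write (I) for the incompressible system, in which $\rho\equiv1$, $\operatorname{div}u=0$, and the pressure is a Lagrange multiplier. Put

$$a=\rho-1,\quad b=B-e_3,\quad U=(a,u,b),\quad h=(a,b),\quad \tau=1+t,\quad x_\perp=(x_1,x_2).$$

The question behind the work of Deng and Zhang [5] is the conjecture of Califano and Chiuderi [3] that energy is dissipated at a rate independent of the resistivity.

### Previous results

**System (I), $\eta=0$.** Lin, Xu and Zhang [13] in two dimensions, and Xu and Zhang [20] in three, proved global existence under an *admissibility condition*: $B_0-e_3$ has zero integral along every field line. Ren, Wu, Xiang and Zhang [14] removed it in two dimensions. Abidi and Zhang [1] removed it in three for compactly supported $b_0$, and obtained the $H^2$ decay rate $t^{-1/4}$ when $b_0=0$. Deng and Zhang [5] state the rate $t^{-1/2}$ for small $b_0\in C_c^\infty$.

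**System (C), $\eta=0$.** Global small solutions are known:

- in the plane (Hu [10], Wu and Wu [18], Zhu [21]);
- in a slab (Tan and Wang [16]);
- on $\mathbb T^3$ for a Diophantine background field (Wu and Zhai [19]);
- on $\mathbb T^3$ for symmetric data (Li, Li, Wu and Xu [12]).

The Cauchy problem on $\mathbb R^3$ is recorded as open in [22], and I know of no later solution.

**Uniformity in $\eta$.** The uniform three-dimensional results known to me require viscosity and resistivity to be equal or nearly equal [2, 9, 17], or keep magnetic diffusion in some directions [7, 23].

### New results

**Theorem 1.** There are $\varepsilon_0,C>0$, depending only on $\mu,\lambda,P$, with the following property. Suppose that
$$\varepsilon:=\|U_0\|_{W^{6,1}(\mathbb R^3)}\le\varepsilon_0,\qquad \operatorname{div}b_0=0,$$
and, for (I), that $a_0=0$ and $\operatorname{div}u_0=0$. Then for every $\eta\in[0,1]$, each of (C) and (I) has a unique global solution $U^\eta\in C([0,\infty);H^3)$ with $u,\eta b\in L^2_{\rm loc}([0,\infty);H^4)$. It satisfies

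$$\tau^{1/4}\|U^\eta\|_{H^3}+\tau^{1/2}\|U^\eta\|_{L^\infty}+\tau^{3/4}\|\partial_3U^\eta\|_{H^1}\le C\varepsilon,\tag{1.1}$$

$$\int_t^\infty\big(\|\nabla u\|_{H^3}^2+\eta\|\nabla b\|_{H^3}^2\big)\,ds\le C\varepsilon^2\tau^{-1/2},\tag{1.2}$$

$$\|U^\eta(t)-U^0(t)\|_{H^1}\le C\varepsilon\min(\eta\tau,1)\,\tau^{-1/4}\le C\varepsilon\eta^{1/4}.\tag{1.3}$$

For such data and $y\in\mathbb R^2$, exactly one field line $\Gamma_y$ of $B_0$ has $x_\perp\to y$ as $x_3\to+\infty$. Parametrize it by $\dot\Gamma_y=(B_0/\rho_0)(\Gamma_y)$ and define its *net displacement*

$$\Theta(y)=\int_{\mathbb R}\big(\dot\Gamma_y(s)-e_3\big)\,ds .$$

The horizontal part of $\Theta$ is the shift between the two ends of the line. The number $-\Theta_3$ is its excess mass per unit flux. For (I), $\Theta\equiv0$ is the admissibility condition.

**Theorem 2.** Let $\eta=0$ in Theorem 1.

(a) One has $\liminf_{t\to\infty}t^{1/4}\|(a,b)(t)\|_{L^2}>0$ if $\Theta\not\equiv0$.

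(b) One has $t^{1/4}\|U(t)\|_{H^3}\to0$ if $\Theta\equiv0$.

(c) If $\Theta\equiv0$ and $(a_0,b_0)$ vanishes for large $|x_3|$, then $\|U(t)\|_{H^3}=O(t^{-1/2})$ and $\|U(t)\|_{L^\infty}=O(t^{-3/4})$.

**Consequence for the conjecture.** The physical energy of the perturbation is
$$\mathcal H_\eta=\int\Big(\tfrac12\rho|u|^2+\tfrac12|b|^2+\rho\int_1^\rho\frac{P(s)-P(1)}{s^2}\,ds\Big)dx\approx\|U^\eta\|_{L^2}^2 .$$
Theorem 1 gives $\mathcal H_\eta\le C\varepsilon^2\tau^{-1/2}$ and $|\mathcal H_\eta-\mathcal H_0|\le C\varepsilon^2\eta\tau^{1/2}$. If $\Theta\not\equiv0$, it follows that for large $t$
$$\mathcal H_0(t)\asymp t^{-1/2},\qquad \mathcal H_\eta(t)=\mathcal H_0(t)\big(1+O(\eta t)\big),$$
with constants independent of $\eta$. This is a sharp form of the Califano–Chiuderi conjecture for small perturbations.

**Relation to [5].** The rate $t^{-1/2}$ in Theorem 1.1 of the arXiv version of [5] holds only for admissible data. For example, take $\rho_0=1$, $u_0=0$ and
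$$b_0=\delta\,\chi(|x_\perp|^2,x_3)\,(-x_2,x_1,0),\qquad 0\le\chi\in C_c^\infty,\quad \chi(0,0)>0,$$
with $\delta>0$ small. The field line at radius $r$ turns through the angle $\delta\int\chi(r^2,x_3)\,dx_3$, so Theorem 2(a) applies. The discrepancy comes from the cut-off corrector (2.15) of [5], which satisfies (2.16) there only when $\Theta\equiv0$. Theorem 2(c) recovers the rate in that case.

### Method and credits

The perturbation spreads over $|x_3|\lesssim t^{1/2}$ but need not spread horizontally. The natural size of $\|\nabla u\|_{L^\infty}$ is then $\varepsilon/t$, so the nonlinearity is critical. We never bound $\int\|\nabla u\|_{L^\infty}dt$. Instead we let the fluid displacement grow like $t^{1/4}$ in Sobolev norms while it stays small pointwise. The critical terms can only cause growth like $t^{C\varepsilon}$, and the gap between the two exponents absorbs them.

Labels adapted to the field and estimates on the displacement come from [1, 13, 16]. The Eulerian use of labels in the presence of diffusion follows Constantin [4]. The cross term in Lemma 4 is of Kawashima type [11], the total pressure is used in [12, 19], and negative Sobolev norms are used in [8].

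Besides standard Sobolev calculus, we use only local well-posedness [6, 11, 15], in the following form. Let $\eta\ge0$, and let $U_0\in H^3$ satisfy the constraints, with $\|a_0\|_{L^\infty}$ small. Then there is a unique solution with $U\in C([0,T];H^3)$ and $u,\eta b\in L^2(0,T;H^4)$, where $T$ depends only on $\|U_0\|_{H^3}$ and the coefficients.

All implicit constants below are independent of $t$, $\varepsilon$ and $\eta\in[0,1]$, except in Section 8, where they may depend on the data.

## 2. Norms and product estimates

Let $\|\cdot\|$ be the $L^2(\mathbb R^3)$ norm and $\Lambda=(-\Delta)^{1/2}$. For integers $j\ge0$ set

$$|f|_\flat=\|\Lambda^{-1/3}f\|,\qquad |f|_j^2=|f|_\flat^2+\|\Lambda^jf\|^2,\qquad |f|_{j*}=|\Lambda^{-1}f|_j .$$

The inner products of the first two norms are $(\cdot,\cdot)_\flat$ and $(\cdot,\cdot)_j$. We have $\|f\|_{H^j}\lesssim|f|_j$ and $|(f,g)_j|\le|f|_{j*}|\nabla g|_j$. For $j\ge1$,

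$$|\nabla f|_{j-1}\lesssim\|f\|_{H^j},\qquad |f|_{j-1}\lesssim|f|_{j*}\lesssim\|f\|_{L^1}+\|f\|_{H^{j-1}}.\tag{2.1}$$

Let $\|f\|_{p,q}$ denote the $L^q$ norm in $x_\perp$ followed by the $L^p$ norm in $x_3$. In the plane we have $L^{3/2}\subset\dot H^{-1/3}$, $\dot H^{2/3}\subset L^6$ and $\dot H^{2/3}\cap\dot H^2\subset L^\infty$. Since $|\xi_\perp|\le|\xi|$, these give

$$|f|_\flat\lesssim\|f\|_{2,3/2},\qquad \|f\|_{2,6}\lesssim|\nabla f|_\flat,\qquad \|f\|_{2,\infty}\lesssim|\nabla f|_1.\tag{2.2}$$

We also use Moser's inequality

$$\|\nabla^if\,\nabla^{j-i}g\|\lesssim\|f\|_\infty\|\nabla^jg\|+\|g\|_\infty\|\nabla^jf\|.\tag{2.3}$$

Finally, define two norms that require no decay in $x_3$:

$$\|f\|_{M^j}=\sum_{|\alpha|\le j}\|\partial^\alpha f\|_{\infty,2},\qquad [f]=\|f\|_{\infty,6}+\|\nabla f\|_{M^1}.$$

Here $\alpha\in\mathbb N^3$. Planar Sobolev embedding gives $\|f\|_\infty\lesssim[f]\lesssim\|f\|_{M^2}$.

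**Lemma 3.** For $f\in L^2$,

$$\|f\|_{M^2}^2\lesssim\|f\|_{H^3}\|\partial_3f\|_{H^1},\qquad [f]^2+\|\nabla f\|_{M^2}^2\lesssim|\nabla f|_3\,|\nabla\partial_3f|_1.\tag{2.4}$$

For $g\in L^2$ and any $f$,

$$|fg|_j\lesssim[f]\,\|g\|_{H^j}\qquad(j=0,1,2),\tag{2.5}$$

$$|fg|_3\lesssim[f]\,\|g\|_{H^3}+\|g\|_\infty\|\nabla^3f\|,\tag{2.6}$$

$$|fg|_j\lesssim\|f\|_{M^j}\,|\nabla g|_{j-1}\qquad(j\ge2).\tag{2.7}$$

If $\mathcal Tg=u\cdot\nabla g+\beta(\nabla u,g)$, with $\beta$ a constant bilinear map, then

$$|(\mathcal Tg,g)_{\dot H^j}|\lesssim\|\nabla u\|_{M^2}\|g\|_{H^j}^2\qquad(j=1,2),\tag{2.8}$$

$$|(\mathcal Tg,g)_{\dot H^3}|\lesssim\big(\|\nabla u\|_\infty\|\nabla^3g\|+\|g\|_\infty\|\nabla^4u\|\big)\|\nabla^3g\|.\tag{2.9}$$

*Proof.* For $\ell>0$ let $\omega=\ell^{-1}\langle\xi\rangle^2+\ell\xi_3^2\langle\xi\rangle^{-2}$, and put $k=\langle\xi_\perp\rangle$. If $|\xi_3|\le k$, then $\omega\ge k^2/\ell+\ell\xi_3^2/(2k^2)$. Otherwise $\omega\ge\xi_3^2/\ell+\ell/2$. Hence $\int\omega^{-1}d\xi_3\le C$, uniformly in $\ell$ and $\xi_\perp$. Cauchy–Schwarz in $\xi_3$ and Plancherel give
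$$\|f\|_{M^2}^2\lesssim\ell^{-1}\|f\|_{H^3}^2+\ell\|\partial_3f\|_{H^1}^2 .$$
Optimizing in $\ell$ proves the first part of (2.4). The second part follows from the first, from (2.2), and from $\|f\|_{\infty,6}^2\le2\|f\|_{2,6}\|\partial_3f\|_{2,6}$.

For the $\flat$ parts of (2.5)–(2.7), use (2.2) and bound $\|fg\|_{2,3/2}$ by $\|f\|_{\infty,6}\|g\|$ or by $\|f\|_{\infty,2}\|g\|_{2,6}$.

The derivative part of (2.6) is (2.3). For those of (2.5) and (2.7), use Leibniz' rule on each horizontal plane and the inclusion $H^i\cdot H^{i'}\subset L^2(\mathbb R^2)$ for $i,i'\ge0$, $i+i'\ge2$. This leaves two terms. In (2.5) we bound $f\nabla^jg$ using $\|f\|_\infty$. In (2.7) we bound $g\nabla^jf$ by $\|g\|_{2,\infty}\|\nabla^jf\|_{\infty,2}$.

In (2.8) and (2.9), integrate the term $u\cdot\nabla\nabla^jg$ by parts. All terms then pair $\nabla^jg$ with some $\nabla^i(\nabla u)\nabla^{j-i}g$. Apply the planar product rule when $j\le2$, and (2.3) when $j=3$. ∎

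## 3. Energy estimates

For (C), let $q=\gamma a+b_3$ and $S=\nabla q-\partial_3b$. The system becomes

$$a_t+\operatorname{div}u=f_a,\qquad u_t-Lu+S=f_u,\qquad b_t-\eta\Delta b-\partial_3u+e_3\operatorname{div}u=f_b.\tag{3.1}$$

Here $f_a=-\operatorname{div}(au)$ and $f_b=\nabla\times(u\times b)$. Thus $f_h:=(f_a,f_b)=\operatorname{div}Q(u,h)$ with $Q$ bilinear. Also $-f_a$ and $-f_b$ have the form $\mathcal Ta$ and $\mathcal Tb$. The remaining term is

$$f_u=\operatorname{div}G+FT,\qquad G=b\otimes b-\big(P(\rho)-P(1)-\gamma a+\tfrac12|b|^2\big)I,$$

$$FT=-\frac a\rho(Lu-S+\operatorname{div}G)-u\cdot\nabla u .$$

In this notation $T=(Lu-S+\operatorname{div}G,\nabla u)$, and $F=F(U)$ is smooth with $F(0)=0$. The function $G=G(h)$ vanishes to second order at $0$.

System (I) is also of the form (3.1). For it we set $a=0$ and $q=0$, and apply the Leray projection to $f_u$. This projection is bounded for $|\cdot|_j$ and $|\cdot|_{j*}$, so everything below applies to both systems.

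Define

$$D_j(U)^2=|\nabla u|_j^2+\eta|\nabla b|_j^2+|\nabla q|_{j-1}^2+|\partial_3b|_{j-1}^2 .$$

Since $a$ is either zero or $(q-b_3)/\gamma$,

$$|\partial_3U|_2+\sqrt\eta\,|\nabla h|_2\lesssim D_3(U).\tag{3.2}$$

**Lemma 4.** For $j=1,3$ there is a quadratic form $E_j(U)\approx|U|_j^2$ such that every solution of (3.1) with $\operatorname{div}b=0$ and arbitrary forcing satisfies

$$\frac d{dt}E_j+cD_j^2\le2\gamma(f_a,a)_j+2(f_b,b)_j+C\big(|f_u|_{j*}+|f_h|_{j-1}\big)D_j .$$

*Proof.* Take $E_j=\gamma|a|_j^2+|u|_j^2+|b|_j^2+\delta(u,S)_{j-1}$ with $\delta>0$ small. In the derivative of the first three terms, the first-order terms of (3.1) cancel. The diffusion terms control $|\nabla u|_j^2+\eta|\nabla b|_j^2$. Next,

$$\frac d{dt}(u,S)_{j-1}=-|S|_{j-1}^2+(Lu+f_u,S)_{j-1}-(\operatorname{div}u,q_t)_{j-1}+(\partial_3u,b_t)_{j-1}.$$

Because $\operatorname{div}b=0$, we have $|S|_{j-1}^2=|\nabla q|_{j-1}^2+|\partial_3b|_{j-1}^2$. Moreover
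$$|Lu|_{j-1}+|h_t|_{j-1}\lesssim|\nabla u|_j+\eta|\nabla b|_j+|f_h|_{j-1}.$$
Young's inequality and (2.1) finish the proof. ∎

We measure the solution by

$$\mathcal E^2=\tau^{-1/2}\big(\mathcal Z^2+|U|_{3*}^2\big)+\tau^{1/2}|U|_3^2+\tau^{3/2}|\partial_3U|_1^2,$$

$$\mathcal D^2=\mathcal E^2+\tau^{3/2}D_3(U)^2+\tau^{5/2}D_1(\partial_3U)^2 .$$

Here $\mathcal Z(t)\ge0$ is a norm of the displacement. It is defined later and plays no role in this section. We assume throughout that
$$\kappa:=\varepsilon+\mathcal E$$
is below a small fixed constant. Section 6 verifies this by continuity.

The negative norms are finite and continuous in time. Indeed, $U_0\in\dot H^{-4/3}$ by (2.1), and all nonlinear terms lie in $L^1\cap L^2$ before projection. So (3.1) gives first $U\in C^1_t\dot H^{-1}$ and then $U\in C^1_t\dot H^{-4/3}$. Energy identities at top order hold for almost every $t$ and are justified by Friedrichs mollifiers.

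**Proposition 5.** With $E_*=\gamma|a|_{3*}^2+|u|_{3*}^2+|b|_{3*}^2$,

$$\frac d{dt}E_*+c|u|_3^2\le C\tau^{-1/2}\mathcal E\mathcal D^2,\tag{3.3}$$

$$\frac d{dt}E_3(U)+cD_3(U)^2\le C\tau^{-3/2}\mathcal E\mathcal D^2,\tag{3.4}$$

$$\frac d{dt}E_1(\partial_3U)+cD_1(\partial_3U)^2\le C\tau^{-5/2}\mathcal E\mathcal D^2.\tag{3.5}$$

*Proof.* By (2.4),

$$\|U\|_{M^2}\lesssim\tau^{-1/2}\mathcal E,\qquad [u]+\|\nabla u\|_{M^2}\lesssim\tau^{-1}\mathcal D.\tag{3.6}$$

By the chain rule, a smooth function of $U$ vanishing at $0$ obeys the same $M^2$ and $H^3$ bounds as $U$. Hence (2.5) and (2.6) give
$$|G|_3\lesssim\tau^{-3/4}\mathcal E^2,\qquad |\partial_3G|_1\lesssim\tau^{-5/4}\mathcal E^2 .$$
It follows that $\|T\|_{H^2}\lesssim\tau^{-3/4}\mathcal D$, and so
$$|FT|_2\lesssim\tau^{-5/4}\mathcal E\mathcal D,\qquad \|FT\|_{L^1}\lesssim\tau^{-1}\mathcal E\mathcal D .$$
Using (2.1) and $|\partial_3(FT)|_{1*}\le|FT|_1$, we obtain

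$$|f_u|_{3*}\lesssim\tau^{-3/4}\mathcal E\mathcal D,\qquad |\partial_3f_u|_{1*}\lesssim\tau^{-5/4}\mathcal E\mathcal D.\tag{3.7}$$

By (2.6),

$$|f_h|_2+|f_h|_{3*}\lesssim|u\otimes h|_3\lesssim[u]\|h\|_{H^3}+\|h\|_\infty\|\nabla^3u\|\lesssim\tau^{-5/4}\mathcal E\mathcal D.\tag{3.8}$$

The energy identity for $E_*$ has error at most $C(|f_u|_{3*}+|f_h|_{3*})|U|_{3*}$. Since $|U|_{3*}\le\tau^{1/4}\mathcal E$, this proves (3.3).

For (3.4), apply Lemma 4 with $j=3$. The $\flat$ parts of $(f_a,a)_3$ and $(f_b,b)_3$ are bounded using (3.8), and the $\dot H^3$ parts using (2.9) and (3.6). Both are $O(\tau^{-3/2}\mathcal E^2\mathcal D)$. The last term of Lemma 4 is controlled by (3.7) and (3.8).

For (3.5), apply Lemma 4 with $j=1$ to $\partial_3U$. By (2.7), (2.5) and (3.2),

$$|\partial_3f_h|_1\lesssim\|h\|_{M^2}|\nabla\partial_3u|_1+[u]\,\|\partial_3h\|_{H^2}\lesssim\tau^{-7/4}\mathcal D^2 .$$

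This is paired with $|\partial_3h|_1\le\tau^{-3/4}\mathcal E$. For the last term of Lemma 4, use (3.7), (3.8) and $|\partial_3f_h|_0\lesssim|f_h|_2$. ∎

These inequalities give no dissipation for $|h|_3^2$ itself. We obtain it from the displacement.

## 4. The displacement

We first choose labels that straighten the initial field. They are not required to approach the identity as $x_3\to+\infty$.

**Lemma 6.** There is a vector field $\zeta$ with
$$B_0\cdot\nabla\zeta=b_0-a_0e_3,\qquad \det(I-\nabla\zeta)=\rho_0 .$$
Writing $m=\partial_3\zeta$, it satisfies

$$\|\zeta\|_{M^5}+\|m\|_{L^1}+\sum_{|\alpha|\le4}\|\partial^\alpha m\|_{1,2}\lesssim\varepsilon.\tag{4.1}$$

Uniformly in $x_\perp$, it tends to $0$ as $x_3\to-\infty$ and to $\Theta=\int m\,dx_3$ as $x_3\to+\infty$.

*Proof.* Divide the first equation by the third component of $B_0$. It becomes
$$\partial_3\zeta+v\cdot\nabla_\perp\zeta=w,$$
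a transport equation with $x_3$ as time. Since $W^{6,1}(\mathbb R^3)$ is an algebra, $\|(v,w)\|_{W^{6,1}}\lesssim\varepsilon$.

Let $p_j(f)(x_3)=\sum_{|\alpha|\le j}\|\partial^\alpha f(\cdot,x_3)\|_{L^2(\mathbb R^2)}$. The embedding $W^{1,1}(\mathbb R^2)\subset L^2$ gives $\int(p_5(v)+p_5(w))\,dx_3\lesssim\varepsilon$.

Suppose first that $v,w\in C_c^\infty$, and take the solution vanishing for very negative $x_3$. In each term of $[\partial^\alpha,v\cdot\nabla_\perp]\zeta$ with $|\alpha|\le5$, both factors carry at most five derivatives and one carries at most three. Thus
$$\frac d{dx_3}p_5(\zeta)\lesssim p_5(v)p_5(\zeta)+p_5(w),\qquad\text{so}\qquad p_5(\zeta)(x_3)\lesssim\int_{-\infty}^{x_3}p_5(w).$$
The general case follows by density, since the same estimate at order zero shows that the approximations converge in $M^0$. The bounds on $m$ follow from $m=w-v\cdot\nabla_\perp\zeta$. This proves (4.1) and the existence of the uniform limits. It also shows that $\nabla\zeta\to0$ uniformly as $x_3\to-\infty$.

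The field lines solve $dx_\perp/dx_3=v$, and $\int\|v(\cdot,x_3)\|_{W^{1,\infty}}dx_3<\infty$. Hence exactly one line $\Gamma_y$ ends at each $y$. Along it, $\frac d{ds}\zeta(\Gamma_y)=\dot\Gamma_y-e_3$. So the limit of $\zeta$ at $+\infty$ is $\Theta$.

Finally let $\phi=x-\zeta$ and $J=\det\nabla\phi$. Then $B_0\cdot\nabla\phi=\rho_0e_3$, and Cramer's rule gives $JB_0/\rho_0=\nabla\phi^1\times\nabla\phi^2$. Taking the divergence shows that $J/\rho_0$ is constant on field lines. It tends to $1$ as $x_3\to-\infty$. ∎

Define $Z$, $z$, $n$ and $r$ by

$$Z_t+u\cdot\nabla Z=u,\qquad Z(0)=\zeta,$$

$$z=Z-\zeta,\qquad n=b-ae_3-B\cdot\nabla Z,\qquad r=b\cdot\nabla Z .$$

Then $z(0)=n(0)=0$. Linear transport theory gives $z\in C_tH^4$, and therefore $n\in C_tH^3$.

The map $\Phi=x-Z$ is transported by $u$. So $\det\nabla\Phi$ solves the continuity equation, and

$$\det(I-\nabla Z)=\rho.\tag{4.2}$$

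Write $D_t=\partial_t+u\cdot\nabla$. We have
$$D_tB=B\cdot\nabla u-B\operatorname{div}u+\eta\Delta b,\qquad D_t\partial_i\Phi=-\partial_iu\cdot\nabla\Phi .$$
Since $n=B\cdot\nabla\Phi-\rho e_3$, these give $n_t+\partial_i(u_in)=\eta\Delta b\cdot\nabla\Phi$. Altogether,

$$b-ae_3=\partial_3z+m+r+n,\qquad z_t=u+f_z,\qquad n_t=\eta\Delta b+f_n,\tag{4.3}$$

where

$$f_z=-u\cdot\nabla Z,\qquad f_n=-\partial_i(u_in)-\eta\Delta b\cdot\nabla Z=-\partial_i\big(u_in+\eta\Delta b_i\,Z\big).$$

The last formula also shows that $n\in C_t\dot H^{-4/3}$. For $t\le t_*:=1/\eta$ we set

$$\mathcal Z^2=|\nabla z|_3^2+\eta^{-1}|n|_{3*}^2 .$$

If $\eta=0$, then $t_*=\infty$ and $n\equiv0$, and all terms containing $\eta^{-1}$ are omitted.

The next lemma shows that the displacement stays small pointwise, although its Sobolev norm may grow.

**Lemma 7.** For $t\le t_*$, we have $[z]+\|\nabla z\|_{M^2}+[Z]+\|\nabla Z\|_{M^2}\lesssim\kappa$.

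*Proof.* Since $\eta\tau\le2$, we have $\|n\|_{H^2}\lesssim\sqrt\eta\,\tau^{1/4}\mathcal E\lesssim\tau^{-1/4}\mathcal E$. By (2.5) and (3.6),
$$\|r\|_{H^2}\lesssim\varepsilon\|b\|_{H^2}+[b]\,\|\nabla z\|_{H^2}\lesssim\tau^{-1/4}\mathcal E .$$
Hence $\partial_3Z=b-ae_3-r-n$ satisfies $\|\partial_3Z\|_{H^2}\lesssim\tau^{-1/4}\mathcal E$.

Let $\ell=\sqrt\tau$ and $\psi(x)=\int_0^\infty e^{-s/\ell}m(x-se_3)\,ds$. Then $\partial_3\psi=m-\psi/\ell$. Young's convolution inequality and (4.1) give $\|\psi\|_{M^4}\lesssim\varepsilon$ and $\|\psi\|_{H^4}\lesssim\varepsilon\tau^{1/4}$. Since $\partial_3(z+\psi)=\partial_3Z-\psi/\ell$,
$$|\nabla(z+\psi)|_3\lesssim\kappa\tau^{1/4},\qquad |\nabla\partial_3(z+\psi)|_1\lesssim\kappa\tau^{-1/4}.$$
Apply (2.4) to $z+\psi$, and use the $M^4$ bounds on $\psi$ and $\zeta$. ∎

## 5. Testing against the displacement

Let $(\cdot,\cdot)$ be either $(\cdot,\cdot)_3$ or $(\cdot,\cdot)_\flat$, with norm $|\cdot|$. For any $z,n,r$ satisfying (4.3), put

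$$N=a+\operatorname{div}z,\qquad W=(u,z)-\tfrac12(Lz,z)+\frac1{2\eta}|\Lambda^{-1}n|^2 .$$

By (4.3) and the definition of $q$,

$$-(S,z)=(q,\operatorname{div}z)-(b,\partial_3z)=-\gamma|a|^2-|b|^2+(q,N)+(b,m+r+n).$$

This also holds for (I), where $a=q=0$. When we differentiate $W$, the terms $(Lu,z)$ and $-(Lz,u)$ cancel. The last term of $W$ contributes $-(b,n)$, which cancels the term $(b,n)$ above. Thus

$$
\begin{aligned}
W'+\gamma|a|^2+|b|^2-|u|^2={}&(b,m)+(b,r)+(q,N)+(f_u,z)\\
&+(u-Lz,f_z)+\eta^{-1}(\Lambda^{-1}f_n,\Lambda^{-1}n).
\end{aligned}\tag{5.1}
$$

The term $(b,m)$ determines the decay rate.

**Lemma 8.** For either inner product, $|(b,m)|\lesssim\sigma_0(t)\,\tau^{-1/2}\mathcal D$, where $\sigma_0\lesssim\varepsilon$. If $\Theta\equiv0$, then $\sigma_0(t)\to0$.

*Proof.* With $\ell=\sqrt\tau$, set
$$\sigma_0^2=\int\frac{\ell}{1+\ell^2\xi_3^2}\big(|\xi_\perp|^{-2/3}+|\xi|^8\big)|\hat m(\xi)|^2\,d\xi .$$
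Cauchy–Schwarz gives
$$|(b,m)|\lesssim\sigma_0\big(\ell^{-1}|b|_2^2+\ell|\partial_3b|_2^2\big)^{1/2}\lesssim\sigma_0\tau^{-1/2}\mathcal D .$$
By Minkowski's inequality and (4.1),
$$\int\sup_{\xi_3}\big(|\xi_\perp|^{-2/3}+|\xi|^8\big)|\hat m|^2\,d\xi_\perp\lesssim\|m\|_{1,3/2}^2+\|\Delta^2m\|_{1,2}^2\lesssim\varepsilon^2 .$$
So $\sigma_0\lesssim\varepsilon$. If $\Theta\equiv0$, the continuous function $\hat m$ vanishes on $\xi_3=0$. Substitute $\xi_3=s/\ell$ and use dominated convergence. ∎

**Proposition 9.** Let $t\le t_*$, use the inner product $(\cdot,\cdot)_3$, and put $\sigma=\sigma_0+\varepsilon\tau^{-1/4}$. The right side of (5.1) is at most
$$C\tau^{-1/2}\big(\kappa\mathcal D^2+\sigma\mathcal D\big).$$

*Proof.* Lemma 8 treats $(b,m)$. For the other terms we repeatedly use (3.6), Lemma 7 and $|\nabla z|_3\le\tau^{1/4}\mathcal E$.

*The term $(b,r)$.* By (2.7) and (2.6),
$$|r|_3\lesssim\varepsilon|b|_3+[b]\,\|\nabla z\|_{H^3}+\|\nabla z\|_\infty|b|_3\lesssim\tau^{-1/4}\kappa\mathcal E .$$
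Multiply by $|b|_3\le\tau^{-1/4}\mathcal E$.

*The term $(q,N)$.* Subtract from (4.2) its value at $t=0$. This gives
$$N=a_0+A:\nabla z,\qquad A=\int_0^1\big(I-\operatorname{cof}(I-\nabla\zeta-s\nabla z)\big)\,ds .$$
The rows of a cofactor matrix of a gradient are divergence free, so $A:\nabla z=\operatorname{div}(A^{\mathsf T}z)$. By (2.2),
$$|A^{\mathsf T}z|_\flat\lesssim\|A\|_{\infty,2}\|z\|_{2,6}\lesssim\kappa|\nabla z|_3 .$$
Also $A:\nabla z$ is a sum of monomials of degree two or three in $(\nabla\zeta,\nabla z)$, each containing $\nabla z$. By (2.3) and (2.7), its $H^3$ norm is $O(\kappa|\nabla z|_3)$. Hence

$$|\Lambda^{-1}N|_\flat+\|\nabla^3N\|\lesssim\varepsilon+\kappa\tau^{1/4}\mathcal E.\tag{5.2}$$

The pairing $(q,N)_3$ is bounded by this quantity times $|\nabla q|_2\le\tau^{-3/4}\mathcal D$.

*The term $(f_u,z)$.* By (3.7), it is at most $|f_u|_{3*}|\nabla z|_3\lesssim\tau^{-1/2}\mathcal E^2\mathcal D$.

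*The term $(u-Lz,f_z)$.* By (2.7) and (2.6),
$$|u\cdot\nabla\zeta|_4+|u\cdot\nabla z|_3\lesssim\kappa|\nabla u|_3+[u]\,|\nabla z|_3\lesssim\tau^{-3/4}\kappa\mathcal D .$$
Since $|u|_3+|\nabla z|_3\lesssim\tau^{1/4}\mathcal E$, this controls everything except $(Lz,u\cdot\nabla z)_{\dot H^3}$. In that term, move one derivative from $L$ onto $u\cdot\nabla z$. Apply (2.9) with $g=\nabla z$ and $g=\operatorname{div}z$, and apply (2.3) to the products $\nabla u\nabla z$. The result is at most
$$C\big(\|\nabla u\|_\infty\|\nabla^4z\|+\|\nabla z\|_\infty\|\nabla^4u\|\big)\|\nabla^4z\|\lesssim\tau^{-1/2}\kappa\mathcal E\mathcal D .$$

*The term containing $f_n$.* The pairing is that of $\dot H^{-4/3}$ plus that of $\dot H^2$. For the first, use the divergence form of $f_n$ and (2.5). For the second, use (2.8) and (2.5). The term is at most
$$C\eta^{-1}\big([u]+\|\nabla u\|_{M^2}\big)|n|_{3*}^2+C\big([Z]+[\nabla Z]\big)|\nabla b|_3\,|n|_{3*}.$$
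Now $|n|_{3*}\le\sqrt\eta\,\tau^{1/4}\mathcal E$ and $\sqrt\eta\,|\nabla b|_3\le\tau^{-3/4}\mathcal D$. So this is $O(\tau^{-1/2}\kappa\mathcal E\mathcal D)$. ∎

## 6. Global existence and uniform decay

### Times $t\le1/\eta$

We have $-(Lz,z)_3\approx|\nabla z|_3^2$ and $|(u,z)_3|\le|u|_{3*}|\nabla z|_3$. So for a large fixed $K$,
$$V:=W+KE_*\approx\mathcal Z^2+|U|_{3*}^2 .$$
By (3.3) and Proposition 9,

$$V'+c|U|_3^2\le C\tau^{-1/2}\big(\kappa\mathcal D^2+\sigma\mathcal D\big).\tag{6.1}$$

For a small fixed $\delta>0$, put

$$\mathcal L=\tau^{-1/2}\big(V+\delta\tau E_3(U)+\delta^2\tau^2E_1(\partial_3U)\big)\approx\mathcal E^2 .$$

Differentiating the weights inside the parentheses produces two positive terms. The term $\delta E_3(U)$ is absorbed by $c|U|_3^2$. By (3.2), the term $2\delta^2\tau E_1(\partial_3U)$ is absorbed by half of $c\delta\tau D_3(U)^2$. Thus (3.4), (3.5) and (6.1) give

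$$\tau\mathcal L'+\tfrac12\mathcal L+c(\mathcal D^2-\mathcal E^2)\le C\big(\kappa\mathcal D^2+\sigma\mathcal D\big).\tag{6.2}$$

The term $\frac12\mathcal L$ comes from the prefactor $\tau^{-1/2}$ and controls $\mathcal E^2$. Therefore, as long as $\kappa$ is below a small fixed constant,

$$\tau\mathcal L'+c\mathcal D^2\le C\sigma^2\le C\varepsilon^2.\tag{6.3}$$

Since $\mathcal L(0)\lesssim\varepsilon^2$ and $\mathcal D^2\gtrsim\mathcal L$, this implies $\mathcal E\lesssim\varepsilon$. For $\varepsilon_0$ small, continuity and local existence extend the solution, with this bound, to all finite $t\le t_*$. When $\eta=0$, this already gives global existence.

### Times $t\ge1/\eta$

Let $\eta>0$. For $t\ge t_*$ we have $\eta^{-1}\le\tau$. We stop transporting the displacement and redefine

$$z(t)=z(t_*)+\int_{t_*}^t\rho u\,ds,\qquad r=0,\qquad n=b-ae_3-\partial_3z-m .$$

By (3.1), the relations (4.3) hold with
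$$f_z=au,\qquad f_n=f_b-f_ae_3-\partial_3(au).$$
Moreover, $N=a+\operatorname{div}z$ is now constant in time. We use (5.1) with the inner product $(\cdot,\cdot)_\flat$, and set

$$\mathcal Z^2=|\nabla z|_\flat^2+\eta^{-1}|\Lambda^{-1}n|_\flat^2 .$$

At $t_*$, the new $n$ equals the old $n$ plus the old $r=\partial_i(b_iZ)$. By (2.5) and Lemma 7, at that time
$$\eta^{-1/2}|\Lambda^{-1}r|_\flat\lesssim\eta^{-1/2}[Z]\,\|b\|\lesssim\varepsilon\tau^{1/4}.$$
So the new $\mathcal E(t_*)$ is still $O(\varepsilon)$.

On the right of (5.1), the terms $(b,m)_\flat$ and $(f_u,z)_\flat$ are bounded as before. By (5.2) at time $t_*$,
$$|(q,N)_\flat|\lesssim\varepsilon\tau^{-1/2}\mathcal D .$$
By (3.8), $|f_z|_3+|\Lambda^{-1}f_n|_\flat\lesssim\tau^{-5/4}\mathcal E\mathcal D$. The last two terms of (5.1) are therefore at most
$$C(1+\eta^{-1/2})\,\tau^{-1}\mathcal E^2\mathcal D\lesssim\tau^{-1/2}\mathcal E^2\mathcal D .$$

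Now take $V=W+KE_*+\eta^{-1}E_3(U)$. The first two terms dissipate $|h|_\flat^2+|u|_3^2$. By (3.2) and (3.4), the third dissipates $\|\nabla^3h\|^2$, with error
$$C\eta^{-1}\tau^{-3/2}\mathcal E\mathcal D^2\le C\tau^{-1/2}\mathcal E\mathcal D^2 .$$
Thus (6.1) holds with $\sigma=\varepsilon$. Since $\eta^{-1}\le\tau$, we again have $\mathcal L\approx\mathcal E^2$. So (6.3) holds, and the continuity argument applies on $[t_*,\infty)$.

### Conclusion

The solution is global. Dividing (6.3) by $\tau$ and integrating on each of the two time ranges, we obtain

$$\mathcal E(t)\lesssim\varepsilon,\qquad \int_s^t\frac{\mathcal D(t')^2}{1+t'}\,dt'\lesssim\varepsilon^2\Big(1+\log\frac{1+t}{1+s}\Big).\tag{6.4}$$

The first bound and (3.6) give (1.1). The second, summed over dyadic intervals, gives (1.2).

## 7. Dependence on the resistivity

Write $U=U^\eta$ and $\bar U=U^0$. A tilde denotes the difference of a quantity evaluated at $U$ and at $\bar U$. The function $\mathcal D$ refers to $U$.

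The difference $\tilde U$ has zero initial data. It solves (3.1) with zero resistivity and forcing $(\tilde f_a,\tilde f_u,\tilde f_b+\eta\Delta b)$. Let $X=|\tilde U|_1$, and let $Y=D_1(\tilde U)$, computed with zero resistivity.

Split $\tilde f_h=\operatorname{div}Q(\tilde u,\bar h)+\operatorname{div}Q(u,\tilde h)$. By (2.7), (2.5) and (3.6),

$$|\operatorname{div}Q(\tilde u,\bar h)|_1\lesssim\varepsilon\tau^{-1/2}Y,\qquad |\operatorname{div}Q(u,\tilde h)|_0\lesssim[u]X\lesssim\min\big(\varepsilon\tau^{-1/2},\tau^{-1}\mathcal D\big)X .$$

Together with (2.8), the second bound shows that $\operatorname{div}Q(u,\tilde h)$ contributes $O(\tau^{-1}\mathcal DX^2)$ to the pairings in Lemma 4.

Next, (2.5) gives $|\tilde G|_1\lesssim\varepsilon\tau^{-1/2}X$, and hence $\|\tilde T\|\lesssim Y+\varepsilon\tau^{-1/2}X$. Therefore

$$\|\tilde FT+\bar F\tilde T\|_{L^1\cap L^2}\lesssim\tau^{-3/4}\mathcal DX+\varepsilon\big(Y+\tau^{-1/2}X\big).$$

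By (2.1), the same bound holds for $|\tilde f_u|_{1*}$. Finally, $|\eta\Delta b|_1\lesssim\varepsilon\eta\tau^{-1/4}$. Lemma 4 now gives

$$\frac d{dt}E_1(\tilde U)+cY^2\lesssim\varepsilon Y^2+\big(\varepsilon\tau^{-1/2}+\tau^{-3/4}\mathcal D\big)XY+\tau^{-1}\mathcal DX^2+\varepsilon\eta\tau^{-1/4}(X+Y).$$

By Young's inequality, for $\varepsilon_0$ small,

$$\frac d{dt}E_1(\tilde U)\le\tau^{-1}\big(\tfrac12+C\mathcal D^2\big)E_1(\tilde U)+C\varepsilon^2\eta^2\tau^{1/2}.$$

By (6.4), the integrating factor from time $s$ to time $t$ is at most $C(1+t)/(1+s)$. Hence $X^2\lesssim\varepsilon^2\eta^2\tau^{3/2}$. Together with (1.1), this proves (1.3) and completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Here $\eta=0$, so $B\cdot\nabla Z=b-ae_3$ for all time.

**(a)** Choose $y$ with $\theta:=|\Theta(y)|>0$. By (2.2) and (6.4), $\|z\|_{2,\infty}\le C\varepsilon\tau^{1/4}$. Let $R=K_1\sqrt\tau$, with $K_1$ a large constant. There are heights $R_+\in[R,2R]$ and $R_-\in[-2R,-R]$ at which
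$$\sup_{x_\perp}|z(t,x_\perp,R_\pm)|\le C\varepsilon K_1^{-1/2}\le\theta/8 .$$
For large $t$, Lemma 6 gives $|\zeta(y,R_+)|\ge7\theta/8$ and $\sup_{x_\perp}|\zeta(x_\perp,R_-)|\le\theta/8$.

Since $B_3\ge1/2$, the field line of $B(t)$ through $(y,R_+)$ is a graph over $x_3$. Along it, $Z=\zeta+z$ changes by at least $\theta/2$ between the two heights, and $dZ/dx_3=(b-ae_3)/B_3$. Cauchy–Schwarz, Agmon's inequality in the plane and (1.1) give

$$\theta\lesssim R^{1/2}\|h\|_{2,\infty}\lesssim\tau^{1/4}\|h\|^{1/2}\|h\|_{H^2}^{1/2}\lesssim\big(\tau^{1/4}\|h\|\big)^{1/2}.$$

This proves (a).

**(b)** By Lemma 8, $\sigma(t)\to0$. By (6.3), $\tau\mathcal L'+c\mathcal L\le C\sigma^2$. Hence $\mathcal L\to0$, and so $\tau^{1/4}\|U\|_{H^3}\to0$.

**(c)** In this case $\zeta$ vanishes outside a horizontal slab, so $\zeta\in H^5$. Repeat Sections 4–6 with the same $Z$, replacing the splitting $Z=\zeta+z$ by $Z=0+Z$. Then $m$ and $\psi$ are replaced by zero. By (4.2), the term $a_0$ disappears from the formula for $N$. Thus (6.2) holds with $\sigma=0$ and $\kappa=\mathcal E$.

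The new $\mathcal E$ differs from the old one by $O(\tau^{-1/4})$, so it tends to zero by (b). For large $t$, (6.2) therefore gives

$$\tau\mathcal L'+\tfrac12\mathcal L\le C\mathcal L^{3/2}.$$

Since $\mathcal L\to0$, this first yields $\mathcal L=O(\tau^{-2/5})$. Then $(\tau^{1/2}\mathcal L)'\le C\tau^{-11/10}$, which is integrable. Hence $\mathcal E=O(\tau^{-1/4})$. The definition of $\mathcal E$ and (3.6) give the two stated rates. ∎
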